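\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\mni}{\medskip\noindent}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mc{O}}
\newcommand{\ol}{\overline}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rd}{\operatorname{rd}}

\title[Conjecture II over $C_2$ fields of characteristic $2$]
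{Hecke modifications and Serre's Conjecture II over $C_2$ fields
of characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that over a $C_2$ field of characteristic $2$ every torsor
under a semisimple, simply connected group is trivial. The new case is
$E_8$. Over an arbitrary field of characteristic $2$ we split every
group of type $E_8$ by a tower of extensions of degree at most $9$.
Over a $C_2$ field of arbitrary characteristic we show that a separable
extension of degree at most $9$ cannot split a nonsplit group of type
$E_8$. The second result uses Hecke modifications on the projective line
to attach a single form of small degree to the group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec-intro}

\noindent
A field $k$ is called $C_2$ if every form of degree $d$ in more than
$d^2$ variables over $k$ has a nontrivial zero. By the theorems of Tsen
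and Lang, see \cite{Lang}, the function field of a surface over an
algebraically closed field is $C_2$. So is the function field of a curve
over a finite field. Over both kinds of fields Serre's Conjecture II
\cite{Serre} holds, i.e., every torsor under a semisimple, simply
connected group is trivial. For curves over finite fields this is due to
Harder \cite{HarderIII}. For surfaces the last case, that of $E_8$, is
due to de Jong, He and Starr \cite{dJHS}.

\mni
Does the conjecture follow from the $C_2$ property alone? For groups
without a factor of type $E_8$ it does, by the work of many authors, see
Theorem \ref{thm-known} and the survey \cite{GilleSurvey}. For $E_8$ the
proofs just mentioned need more. They study spaces of sections of a flag
bundle over a curve, and an abstract $C_2$ field does not come with a
curve. The work of de Jong, He and Starr does suggest that the answer is
yes. They show that flag varieties of Picard number $1$ are rationally
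simply connected, and this is the geometric counterpart of the inequality
$d^2 \leq n$ for a hypersurface of degree $d$ in $\PP^n$.

\mni
The trouble is to find equations to which the inequality can be applied.
For $E_6$ there is a cubic form in $27$ variables, and for $E_7$ there is
a quartic form in $56$ variables. The smallest representation of $E_8$ is
its Lie algebra, of dimension $248$. In characteristic $0$ the basic
invariants have degrees $2, 8, 12, 14, 18, 20, 24, 30$, and the squares
of these add up to $2608$. As far as we know, the case of $E_8$ over a
general $C_2$ field has not been settled in any characteristic. In this
paper we settle it in characteristic $2$.

\begin{thm}
\label{thm-A}
See Theorem \ref{thm-main}.
Let $k$ be a $C_2$ field of characteristic $2$, not necessarily perfect.
Every torsor under a semisimple, simply connected group over $k$ is
trivial. In particular every group of type $E_8$ over $k$ is split.
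\end{thm}

\noindent
The proof goes up a tower of fields and then comes back down. The way up
uses the characteristic and nothing else about the field.

\begin{thm}
\label{thm-B}
See Theorem \ref{thm-tower}.
Let $k$ be any field of characteristic $2$ and let $H$ be a group of type
$E_8$ over $k$. There are fields $k = k_0 \subset k_1 \subset \ldots
\subset k_m$ with $[k_{i+1} : k_i] \leq 9$ such that $H$ is split over
$k_m$.
\end{thm}

\noindent
Such a tower cannot split a generic maximal torus. Indeed, the Weyl group
has the simple subquotient $\Omega_8^+(\FF_2)$, which has no nontrivial
action on fewer than $120$ letters. So we have to find a special torus.
In characteristic $2$ the squaring operation on the Lie algebra gives
invariants of degrees $2$, $3$, $5$ and $9$. We solve these four
equations by Sylvester's method of obliteration \cite{Sylvester}, which
needs only $138$ of the $248$ variables. A semisimple solution is tangent
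to a torus whose Galois group preserves a nonzero totally singular
subspace of the root lattice modulo $2$. The isomorphism
$\mathrm{GL}_4(\FF_2) \cong A_8$ does the rest. The idea of splitting
$E_8$ by making invariants vanish goes back to Tits \cite{Tits}, see also
\cite{Totaro} and \cite{Reichstein}. On a Cartan subalgebra our four
forms are the sequence that Quillen \cite{Quillen} attaches to a
quadratic form over $\FF_2$, and their degrees appear in Kac's work on
$E_8$ modulo $2$, see \cite{Kac}.

\mni
The way down uses the $C_2$ property and works in every characteristic.

\begin{thm}
\label{thm-C}
See Theorem \ref{thm-descent}.
Let $k$ be a $C_2$ field of any characteristic and let $H$ be a group of
type $E_8$ over $k$. If $H$ is split by a separable extension of degree
at most $9$, then $H$ is split.
\end{thm}

\noindent
The extension need not be Galois, and its Galois closure need not be
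solvable. The closest earlier results we know are those of Harder,
Chernousov and Gille on cyclic extensions of degree $2$, $3$ and $5$, see
\cite{GilleBook}. Gille's arguments also pass through torsors on the
projective line, see \cite{GilleQS}.

\mni
Here is the idea. Suppose $H$ is split by an extension $L/k$ of degree
$n$. Place $\operatorname{Spec}(L)$ on $\PP^1_k$ and modify the trivial
$H$-torsor at that point. The modifications are parametrized by the
affine Grassmannian over $L$, and this contains a $\PP^8$. The
modifications which are geometrically nontrivial form a theta divisor,
and we show it has degree $1$ in each of the $n$ conjugate copies of
$\PP^8$. Thus we get a single form of degree $n$ in $9n$ variables over
$k$. A nontrivial zero of this form gives an unstable torsor on
$\PP^1_k$, and hence shows that $H$ is isotropic. For $n \leq 8$ we have
$9n > n^2$ and a zero exists. For $n = 9$ we are one variable short. We
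make up for it with a quadric of dimension $14$ in the affine
Grassmannian and a variant of Lang's substitution of normic forms.

\mni
{\bf Application I.} Theorem \ref{thm-A} applies to the function field of
a curve over any $C_1$ field of characteristic $2$, see Corollary
\ref{cor-curves}. This contains the characteristic $2$ cases of the
theorems of Harder and of de Jong, He and Starr. In that characteristic
both are therefore consequences of the theorem of Tsen and Lang. For
earlier results over constant fields that are not algebraically closed,
see \cite{Starr}.

\mni
{\bf Application II.} Tits asked whether every $E_8$-torsor can be split
by radicals. In this direction Reichstein \cite{Reichstein} proved that
the resolvent degree of $E_8$ is at most $5$. Theorem \ref{thm-B} lowers
the bound to $4$ in characteristic $2$, see Corollary \ref{cor-rd}.

\mni
These results fall short of the full conjecture in two ways. We do not
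treat fields of cohomological dimension $2$ which are not $C_2$. And we
do not know Theorem \ref{thm-B} in any characteristic other than $2$.

\section{Systems of forms}
\label{sec-forms}

\noindent
This section contains two lemmas on solving equations. A form, or a
system of forms, is \emph{anisotropic} if it has no nontrivial zero over
the ground field. We will use two theorems of Lang and Nagata, see
\cite{Lang} and \cite{Nagata}. First, a finite extension of a $C_2$ field
is $C_2$. Second, over a $C_2$ field any $s$ forms of the \emph{same}
degree $D$ in more than $sD^2$ variables have a nontrivial common zero.
For forms of different degrees we need the following.

\begin{lem}
\label{lem-mixed}
Let $k$ be a $C_2$ field. Assume there is an anisotropic form $\Phi$ of
degree $d$ in $d^2$ variables over $k$. Then any $r$ quadratic forms and
one form of degree $d$ in $N > 4r + d^2$ variables have a nontrivial
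common zero.
\end{lem}

\begin{proof}
Write the system as $q : k^N \to k^r$ and $\tau : k^N \to k$, and suppose
it is anisotropic. Fix $b \geq 1$. Set $M = (Nd^2)^b$ and
$V_j = k^{M/N^j}$ for $0 \leq j \leq b$. For $j < b$ group the
coordinates of $V_j$ into blocks of size $N$. Applying $\tau$ and $q$ to
each block gives maps
$$
\tau : V_j \longrightarrow V_{j+1}
\quad\text{and}\quad
q : V_j \longrightarrow k^{rM/N^{j+1}}.
$$
For $x_0 \in V_0$ put $x_{j+1} = \tau(x_j)$ and $w_j = q(x_j)$. If
$w_0, \ldots, w_{b-1}$ and $x_b$ are all zero, then $x_0 = 0$ by
descending induction on $j$.

\mni
The coordinates of $w_j$ are forms of degree $2d^j$ in $x_0$. Apply
$\Phi$ to them in blocks of size $d^2$, and do this $b - j$ times in all.
This gives $rM/(N^{j+1}d^{2(b-j)})$ forms of degree $D = 2d^b$, which
vanish at $x_0$ only if $w_j = 0$. The squares of the coordinates of
$x_b$ are $M/N^b$ more forms of degree $D$. Altogether we have an
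anisotropic system of $s$ forms of degree $D$ in $M$ variables, where
$$
\frac{sD^2}{M}
= \frac{4r}{N}\sum_{j=0}^{b-1}\Big(\frac{d^2}{N}\Big)^j
+ 4\Big(\frac{d^2}{N}\Big)^b
\leq \frac{4r}{N - d^2} + 4\Big(\frac{d^2}{N}\Big)^b.
$$
For $b \gg 0$ the right hand side is less than $1$. This contradicts the
theorem of Lang and Nagata.
\end{proof}

\begin{defn}
\label{defn-closed}
A field $k$ is \emph{$9$-closed} if every nonconstant polynomial of
degree at most $9$ over $k$ has a root in $k$.
\end{defn}

\noindent
If $k$ is $9$-closed, then every continuous action of its absolute Galois
group on a set with at most $9$ elements is trivial. A $9$-closed field
of characteristic $2$ is perfect. The next lemma is an instance of
Sylvester's obliteration.

\begin{lem}
\label{lem-sylvester}
Let $k$ be $9$-closed. Any four forms of degrees $2$, $3$, $5$ and $9$ in
at least $138$ variables over $k$ have a nontrivial common zero.
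\end{lem}

\begin{proof}
A system of type $m = (m_2, m_3, m_4, m_5)$ consists of $m_d$ forms of
degree $d$ for $d = 2, \ldots, 5$, where a form is allowed to be zero.
Let $v(m)$ be the least $N$ such that every system of type $m$ in at
least $N$ variables has a nontrivial zero. Define $l(m)$ in the same way,
asking instead for a $2$-dimensional subspace on which the system
vanishes. A priori these numbers may be infinite. A binary form of degree
at most $9$ has a nontrivial zero. Hence in $l(m)$ or more variables we
can solve a system of type $m$ together with one further equation of
degree at most $9$. In particular it suffices to show that
$l(1,1,0,1) \leq 138$.

\mni
Set $|m| = \sum m_d$ and $m'_j = \sum_{d \geq j} m_d$. We claim that
$$
l(m) \leq 1 + |m| + v(m').
$$
Consider a system of type $m$ in at least this many variables. Since
$v(m) \leq v(m')$ it has a nontrivial zero $x$. For each form $f$ of the
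system, of degree $d$ say, write
$$
f(sx + ty) = \sum\nolimits_{j=1}^d s^{d-j}t^j f_j(y),
$$
so that $f_j$ has degree $j$. Restrict $y$ to a hyperplane not containing
$x$ and impose the $|m|$ linear equations $f_1(y) = 0$. The forms $f_j$
with $j \geq 2$ make up a system of type $m'$ in at least $v(m')$
remaining variables. A nontrivial zero $y$ of this system and $x$ span
the subspace we want. This proves the claim.

\mni
For quadrics we get $v(r,0,0,0) \leq l(r-1,0,0,0) \leq r + v(r-1,0,0,0)$.
As $v(0,0,0,0) = 1$ this gives $v(12,0,0,0) \leq 79$. Finally we have
\begin{align*}
l(1,1,0,1) & \leq 4 + v(3,2,1,1), \\
v(3,2,1,1) \leq l(3,2,1,0) & \leq 7 + v(6,3,1,0), \\
v(6,3,1,0) \leq l(6,3,0,0) & \leq 10 + v(9,3,0,0), \\
v(9,3,0,0) \leq l(9,2,0,0) & \leq 12 + v(11,2,0,0), \\
v(11,2,0,0) \leq l(11,1,0,0) & \leq 13 + v(12,1,0,0), \\
v(12,1,0,0) \leq l(12,0,0,0) & \leq 13 + v(12,0,0,0),
\end{align*}
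and $4 + 7 + 10 + 12 + 13 + 13 + 79 = 138$.
\end{proof}

\section{Groups of type \texorpdfstring{$E_8$}{E8}}
\label{sec-groups}

\noindent
Let $k$ be a field with separable closure $k_s$ and algebraic closure
$\ol{k}$. From now on $G$ denotes the split group of type $E_8$. It is
simply connected and adjoint, and $\Aut(G) = G$. Hence every group $H$ of
type $E_8$ over $k$ is the automorphism group of a $G$-torsor $E$, and
$H$ is split if and only if $E$ is trivial. We write $\hh = \Lie(H)$.
A semisimple group is \emph{isotropic} if it contains a copy of $\Gm$
over $k$.

\mni
Let $\Lambda$ be the $E_8$ lattice. We identify roots with coroots. The
quadratic form $q(\lambda) = (\lambda, \lambda)/2$ induces a
nondegenerate quadratic form on $\Lambda/2\Lambda$.

\begin{lem}
\label{lem-lattice}
With notation as above.
\begin{enumerate}
\item Every class in $\Lambda/2\Lambda$ with $q = 1$ contains exactly two
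roots, and they are opposite.
\item Every nonzero class with $q = 0$ contains exactly $16$ vectors
$\lambda$ with $(\lambda, \lambda) = 4$. They form $8$ mutually
orthogonal pairs of opposite vectors.
\item The space $\Lambda/2\Lambda$ has a totally singular subspace of
dimension $4$.
\end{enumerate}
\end{lem}

\begin{proof}
This is classical. If $\lambda \equiv \mu \bmod 2\Lambda$ and
$\lambda \neq \pm\mu$, then $(\lambda \pm \mu, \lambda \pm \mu) \geq 8$
for both signs. This is impossible for two roots, and it forces two
vectors of square $4$ to be orthogonal. Thus the $240$ roots occupy $120$
classes, and the $2160$ vectors of square $4$ occupy at least
$2160/16 = 135$ other nonzero classes. Since $120 + 135 = 255$ we get (1)
and (2). A nondegenerate quadratic form in $8$ variables over $\FF_2$ has
$135$ nontrivial zeros if it is split and $119$ if it is not. This
gives (3).
\end{proof}

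\noindent
On the Chevalley form of $\Lie(G)$ over $\ZZ$, the Killing quadratic form
divided by $120$ is
\begin{equation}
\label{eq-Q}
Q\Big(\lambda + \sum\nolimits_\alpha c_\alpha e_\alpha\Big)
= q(\lambda) + \sum\nolimits_{\alpha > 0} c_\alpha c_{-\alpha}.
\end{equation}
It is $G$-invariant. Hence it defines an $H$-invariant quadratic form $Q$
on $\hh$, in every characteristic. Let $B$ be the polar bilinear form of
$Q$. If $T \subset H$ is a maximal torus, we identify its cocharacter
lattice over $k_s$ with $\Lambda$. Then $\Gal(k_s/k)$ acts on $\Lambda$
by isometries, $\Lie(T) \otimes_k k_s = \Lambda \otimes k_s$ with the
diagonal Galois action, and $Q$ restricts to $q$.

\begin{lem}
\label{lem-torus}
Every semisimple element $x \in \hh$ lies in $\Lie(T)$ for some maximal
torus $T \subset H$ defined over $k$.
\end{lem}

\begin{proof}
The centralizer $Z$ of $x$ is smooth and defined over $k$, and over
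$\ol{k}$ there is a maximal torus $T'$ of $H$ with $x \in \Lie(T')$, see
\cite[9.1 and 11.8]{Borel}. By \cite[18.2]{Borel} the group $Z^0$ has a
maximal torus $T$ defined over $k$. It is conjugate to $T'$ by an element
of $Z^0(\ol{k})$, and this element fixes $x$.
\end{proof}

\begin{lem}
\label{lem-kernel}
Suppose $H$ is isotropic and not split. Then there is a split, simple,
simply connected group $G_1$ of type $A_r$, $D_r$ or $E_r$ with
$r \leq 7$, and a $G_1$-torsor over $k$ whose automorphism group $H_1$ is
anisotropic.
\end{lem}

\begin{proof}
A minimal parabolic subgroup of $H$ over $k$ gives a reduction of $E$ to
a standard parabolic subgroup of $G$, which is neither $G$ nor a Borel
subgroup. We can reduce further to its Levi subgroup $M$. As $M/[M,M]$ is
a split torus, we can reduce to $[M,M]$ by Hilbert's Theorem 90. The
group $[M,M]$ is a nonempty product of groups $G_1$ as in the statement.
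Its twist is anisotropic because the parabolic subgroup was minimal. Take
any factor.
\end{proof}

\begin{lem}
\label{lem-isoclosed}
Let $k$ be $9$-closed of characteristic $2$. If $H$ is isotropic, then it
is split.
\end{lem}

\begin{proof}
If not, let $G_1$ and $H_1$ be as in Lemma \ref{lem-kernel}. Since $H_1$
is an inner form, the Galois group acts on the cocharacters of a maximal
torus of $H_1$ through the Weyl group. In types $A_r$ and $D_r$ this is a
subgroup of $S_8$ or of $(\ZZ/2\ZZ)^7 \rtimes S_7$. As $k$ is $9$-closed
the action is trivial. So $H_1$ is split, a contradiction.

\mni
In type $E_6$, resp.\ $E_7$, let $V$ be the minuscule representation of
$G_1$ of dimension $27$, resp.\ $56$. It has a nonzero invariant form $f$
of degree $d = 3$, resp.\ $4$, obtained by reducing a primitive invariant
over $\ZZ$. In every characteristic $G_1 \times \Gm$ has a dense orbit on
$V$, because $V$ is the first graded piece of the nilradical of a
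parabolic subgroup of $E_7$, resp.\ $E_8$, see \cite[Theorem 2]{ABS}.
Thus if $g$ is any invariant form of degree $e > 0$, then $g^d/f^e$ is
constant. It follows that every zero of $f$ has the origin in the closure
of its orbit.

\mni
Now twist $(V, f)$ by the $G_1$-torsor. The twisted form has a nontrivial
zero $v$ over $k$, since $d \leq 9$. As $k$ is perfect, Kempf's theorem
\cite[Corollary 4.3]{Kempf} gives a cocharacter of $H_1$ over $k$ which
contracts $v$ to the origin. Hence $H_1$ is isotropic, a contradiction.
\end{proof}

\noindent
We end this section with what we need from the literature on the other
types.

\begin{thm}
\label{thm-known}
Let $k$ be a $C_2$ field. Let $G'$ be a semisimple, simply connected
group over $k$ with no factor of type $E_8$. Assume either that $G'$ is
split or that $k$ has characteristic $2$. Then $H^1(k, G')$ is trivial.
\end{thm}

\begin{proof}
We have stated only the two cases that we use. Reduced norms are
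surjective over all finite extensions of $k$. This says that $k$ has
separable dimension at most $2$, see \cite[Th\'eor\`eme 7]{GilleRost}.
Over a field of separable dimension at most $2$ the vanishing is known in
the following cases:
\begin{enumerate}
\item classical groups, see \cite{BP} and \cite{BFT},
\item quasi-split groups with no factor of type $E_8$, and hence all
groups of type $G_2$ or $F_4$, see \cite{GilleQS} and \cite{GilleBook},
and
\item groups of trialitarian type $D_4$, of type $E_6$, or of type $E_7$,
whose Tits algebras have index at most $2$, $3$, or $4$ respectively, see
\cite[8.1.5, 8.2.4 and 8.3.2]{GilleBook}.
\end{enumerate}
See also \cite{Chernousov} for (2) and (3) in characteristic not $2$ or
$3$. The Tits algebras in (3) have period dividing $2$ or $3$. For these
periods the index equals the period over a $C_2$ field, see
\cite[Theorem 6.2]{Artin}.

\mni
Let us recall the reason for the last fact in characteristic $2$. After
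adjoining the cube roots of unity in the case of period $3$, the classes
in question are sums of classes of algebras of prime degree, by the
theorems of Albert and of Merkurjev and Suslin. So it is enough that any
two such division algebras share a maximal subfield. For quaternion
algebras this holds because the Albert form has $6$ variables. For
algebras of degree $3$ one looks for two elements of trace zero with the
same characteristic polynomial. This is one quadric and one cubic in $16$
variables, and Lemma \ref{lem-mixed} applies with $\Phi$ a reduced norm.
\end{proof}

\begin{cor}
\label{cor-isoC2}
Over a $C_2$ field of any characteristic, an isotropic group of type
$E_8$ is split.
\end{cor}

\begin{proof}
By Theorem \ref{thm-known} the torsor of Lemma \ref{lem-kernel} cannot
exist.
\end{proof}

\section{Four invariants in characteristic \texorpdfstring{$2$}{2}}
\label{sec-invariants}

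\noindent
In this section $k$ has characteristic $2$. The restricted Lie algebra
$\hh$ has an operation $x \mapsto x^{[2]}$. It satisfies
$$
(x + y)^{[2]} = x^{[2]} + [x, y] + y^{[2]}
\quad\text{and}\quad
(cx)^{[2]} = c^2 x^{[2]},
$$
so it is a homogeneous quadratic map. Writing $x^{[4]}$ and $x^{[8]}$ for
its iterates, we obtain four forms
$$
\xi_0(x) = Q(x), \quad
\xi_1(x) = B(x, x^{[2]}), \quad
\xi_2(x) = B(x, x^{[4]}), \quad
\xi_3(x) = B(x, x^{[8]})
$$
on $\hh$, of degrees $2$, $3$, $5$ and $9$. On the Lie algebra
$\Lambda \otimes \ol{k}$ of a maximal torus the operation is the
Frobenius map $F(\lambda \otimes c) = \lambda \otimes c^2$. The set of
fixed points of $F$ is $\Lambda/2\Lambda$.

\begin{lem}
\label{lem-singular}
Let $x \in \Lambda \otimes \ol{k}$ be a common zero of
$\xi_0, \ldots, \xi_3$. Then the span $U$ of $x, Fx, F^2x, F^3x$ equals
$U_0 \otimes \ol{k}$, where $U_0 = U \cap (\Lambda/2\Lambda)$ is a
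totally singular subspace of $\Lambda/2\Lambda$.
\end{lem}

\begin{proof}
The form $q$ is defined over $\FF_2$. So for $0 \leq i < j \leq 3$ we
have
$$
B(F^ix, F^jx) = \xi_{j-i}(x)^{2^i} = 0,
$$
and likewise $Q(F^ix) = \xi_0(x)^{2^i} = 0$ for all $i$. Thus $U$ is
totally singular. A subspace stable under $F$ is defined over $\FF_2$, so
it remains to show that $FU = U$.

\mni
If $\dim U < 4$, then some $F^jx$ with $j \leq 3$ is in the span of the
earlier ones, and the assertion follows. Suppose $\dim U = 4$. The
maximal totally singular subspaces fall into two families, and two of
them are in the same family if and only if their intersection has even
dimension. By Lemma \ref{lem-lattice} there is a maximal totally singular
subspace $U'$ with $FU' = U'$. Then $\dim(U \cap U') = \dim(FU \cap U')$,
so $U$ and $FU$ are in the same family. But $U \cap FU$ contains the
three independent vectors $Fx$, $F^2x$ and $F^3x$. Hence it has
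dimension $4$.
\end{proof}

\begin{prop}
\label{prop-closed}
Over a $9$-closed field of characteristic $2$ every group $H$ of type
$E_8$ is split.
\end{prop}

\begin{proof}
By Lemma \ref{lem-sylvester} there is a nonzero $x \in \hh$ at which
$\xi_0, \ldots, \xi_3$ vanish. The field $k$ is perfect, so the nilpotent
part of $x$ lies in $\hh$. A nilpotent element has the origin in the
closure of its orbit. Thus if the nilpotent part is nonzero, then $H$ is
isotropic by \cite[Corollary 4.3]{Kempf}, and Lemma \ref{lem-isoclosed}
applies.

\mni
So we may assume $x$ is semisimple. Choose a maximal torus $T$ over $k$
with $x \in \Lie(T)$, see Lemma \ref{lem-torus}. Let $U_0$ be as in Lemma
\ref{lem-singular}. It is nonzero of dimension at most $4$. It is stable
under the Galois group, because the vectors $F^ix$ are defined over $k$.
Now $\mathrm{GL}(U_0)$ embeds in $\mathrm{GL}_4(\FF_2)$, which is
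isomorphic to the alternating group on $8$ letters. As $k$ is $9$-closed,
the Galois group acts trivially on $U_0$.

\mni
Pick a nonzero class in $U_0$. The Galois group permutes the $8$ pairs
$\pm\lambda_1, \ldots, \pm\lambda_8$ attached to it by Lemma
\ref{lem-lattice}. Hence it fixes each pair, and then it fixes each
$\lambda_i$. These vectors span a sublattice of finite index in
$\Lambda$. Therefore $T$ is split.
\end{proof}

\begin{thm}
\label{thm-tower}
Let $k$ be any field of characteristic $2$ and let $H$ be a group of type
$E_8$ over $k$. There are fields $k = k_0 \subset k_1 \subset \ldots
\subset k_m$ with $[k_{i+1} : k_i] \leq 9$ such that $H$ is split over
$k_m$.
\end{thm}

\begin{proof}
Consider the subfields of $\ol{k}$ which are at the top of such a tower.
The compositum of two of them is another one, so their union is a field.
It is $9$-closed. By Proposition \ref{prop-closed} the group $H$ is split
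over the union, and hence over one of its members.
\end{proof}

\section{Hecke modifications}
\label{sec-hecke}

\noindent
In this section the characteristic is arbitrary. We use the following
form of Grothendieck's theorem on the projective line.

\begin{thm}
\label{thm-P1}
See \cite{GilleLine} and \cite{Anschutz}. Let $H$ be a reductive group
over a field $k$. An $H$-torsor on $\PP^1_k$ which is trivial at a
rational point is induced from $\OO(1)$ by a cocharacter $\Gm \to H$
defined over $k$.
\end{thm}

\noindent
Let $\Gr$ be the affine Grassmannian of $G$, with base point $o$. Thus
$\Gr(K) = G(K((\pi)))/G(K[[\pi]])$ for a field $K$. A reference which
covers all characteristics is \cite{Faltings}. Fix a split maximal torus
$T_0$ of $G$ and a Borel subgroup containing it, and let $I$ be the
corresponding Iwahori subgroup. The affine Dynkin diagram is
$$
\begin{array}{ccccccccccccccc}
1 & - & 3 & - & 4 & - & 5 & - & 6 & - & 7 & - & 8 & - & 0 \\
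  &   &   &   & | &   &   &   &   &   &   &   &   &   &   \\
  &   &   &   & 2 &   &   &   &   &   &   &   &   &   &
\end{array}
$$
Let $J$ be a proper set of nodes which contains $0$. The Levi subgroup
$M_J$ of the parahoric subgroup of type $J$ is a split reductive group
with diagram $J$. Its orbit $Y_J = M_J \cdot o \subset \Gr$ is the flag
variety of $M_J$ for the maximal parabolic subgroup attached to the node
$0$. We need three cases.
\begin{enumerate}
\item If $J = \{0\}$, then $Y_J \cong \PP^1$. We call this curve
$\ell_0$. It is stable under $I$.
\item If $J$ omits only the node $2$, then $M_J$ has type $A_8$ and
$Y_J = \PP(V)$ with $\dim V = 9$.
\item If $J$ omits only the node $1$, then $M_J$ has type $D_8$ and $Y_J$
is a smooth split quadric in $\PP(V)$ with $\dim V = 16$.
\end{enumerate}
In cases (2) and (3) the curve $\ell_0 \subset Y_J$ is a line of
$\PP(V)$.

\mni
Suppose we have a $G$-torsor on $\PP^1$, a rational point with local
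coordinate $\pi$, and a trivialization of the torsor on the formal disc
at this point. A point $y$ of $\Gr$ is a torsor on the disc together with
a trivialization on the punctured disc. By \cite{BL} we may glue it to
the restriction of the given torsor to the complement of the point. The
result is the \emph{Hecke modification} by $y$. The point $y = o$ gives
back the original torsor.

\begin{lem}
\label{lem-line}
Let $K$ be a field and let $g \in G(K((\pi)))$. Consider the
modifications of the trivial $G$-torsor on $\PP^1_K$ at the point
$t = c$, where $c \in K$ and $\pi = t - c$. There is a $K$-rational point
$y_0$ of the curve $g\ell_0$ such that all the other $\ol{K}$-points of
$g\ell_0$ give isomorphic torsors over $\ol{K}$.
\end{lem}

\begin{proof}
The complement of $c$ has coordinate ring $K[\pi^{-1}]$. Hence the
isomorphism class of the modification by $y \in \Gr(\ol{K})$ depends only
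on the orbit of $y$ under $G(\ol{K}[\pi^{-1}])$. By the Birkhoff
decomposition, see \cite[Section 2]{Faltings}, we can write
$g = \gamma w i$. Here $\gamma \in G(K[\pi^{-1}])$, the element
$w \in G(K((\pi)))$ normalizes $T_0$, and $i \in I(K)$. Since
$i\ell_0 = \ell_0$ we may assume that $g = w$.

\mni
The group $wM_{\{0\}}w^{-1}$ has two root subgroups. They are
$a \mapsto u_\beta(a\pi^m)$ and $a \mapsto u_{-\beta}(a\pi^{-m})$ for
some root $\beta$ and integer $m$. Each of them fixes one rational point
of $w\ell_0$ and acts transitively on the complement. At least one of
them lies in $G(\ol{K}[\pi^{-1}])$.
\end{proof}

\begin{hyp}
\label{hyp-hecke}
Here $k$ is a field, $E$ is a $G$-torsor over $k$, and $H = \Aut(E)$. We
are given a separable field extension $L = k(\theta)$ of degree $n$ and a
trivialization of $E$ over $L$. The variety $Y \subset \PP(V)$ over $k$
is as in case (2) or case (3) above, and $R$ is the Weil restriction of
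$Y_L$ from $L$ to $k$.
\end{hyp}

\noindent
Let $z \in \AAA^1_k \subset \PP^1_k$ be the closed point defined by the
minimal polynomial of $\theta$. For a $k$-algebra $A$ the completion of
$A[t]$ along $z$ is $(A \otimes_k L)[[\pi]]$, with $t = \theta + \pi$.
This is where separability is used. The constant torsor
$E \times \PP^1$ comes with a trivialization over this ring. So we may
modify it along $z$ by any point of $R(A) = Y(A \otimes_k L)$. In this
way we obtain a $G$-torsor $\mc{E}$ on $\PP^1 \times R$, which agrees
with the constant torsor away from $z$.

\mni
Over $k_s$ we have $R = Y^n$, and $\mc{E}_{(y_1, \ldots, y_n)}$ is the
modification by $y_i$ at the $i$th conjugate $\theta_i$ of $\theta$, for
$i = 1, \ldots, n$. Let $\Theta \subset Y^n$ be the set of points $y$
such that $\mc{E}_y$ is geometrically nontrivial. The next lemma is a
form of the known fact that the theta divisor has level one, see
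\cite{KNR} and \cite{Faltings}. We give a direct proof.

\begin{lem}
\label{lem-theta}
In Situation \ref{hyp-hecke} the set $\Theta$ is closed and stable under
$\Gal(k_s/k)$. With its reduced structure it is a divisor of class
$\OO(1, \ldots, 1)$ on $Y^n$ over $k_s$.
\end{lem}

\begin{proof}
Galois stability holds because $\mc{E}$ is defined over $k$. The torsor
induced from $\OO(1)$ by a cocharacter $\lambda$ has adjoint bundle
$\OO^{\oplus 8} \oplus \bigoplus_\alpha \OO((\alpha, \lambda))$. By
Theorem \ref{thm-P1} we see that $y \in \Theta$ if and only if
$\ad(\mc{E}_y)(-1)$ has nonzero cohomology. This bundle has Euler
characteristic $0$. Hence $\Theta$ is locally the zero set of a
determinant.

\mni
The point $(o, \ldots, o)$ is not in $\Theta$. On the other hand $\ell_0$
contains a point $y_1 = \alpha(\pi) \cdot o$, where $\alpha$ is a coroot.
The torsor at $(y_1, o, \ldots, o)$ is induced from $\OO(1)$ by
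$\pm\alpha$, so this point is in $\Theta$. Therefore $\Theta$ is a
nonzero divisor, of class $\OO(a_1, \ldots, a_n)$ say. The Galois group
permutes the factors transitively, so all the $a_i$ are equal to one
integer $a \geq 1$.

\mni
To see that $a \leq 1$, write $Y = Y_J$ and consider the morphism
$$
M_J \times \ell_0 \times Y^{n-1} \longrightarrow Y^n, \quad
(g, y, y_2, \ldots, y_n) \longmapsto (gy, y_2, \ldots, y_n).
$$
It is smooth and surjective, so the inverse image of $\Theta$ is a
reduced divisor. Let $K$ be a separable closure of the function field of
$M_J \times Y^{n-1}$, and let $(g, y_2, \ldots, y_n)$ be the tautological
$K$-point. Then $\Theta$ meets the line
$g\ell_0 \times \{(y_2, \ldots, y_n)\}$ in a \emph{reduced} finite
$K$-scheme $D$ of degree $a$.

\mni
The torsor $\mc{E}' = \mc{E}_{(o, y_2, \ldots, y_n)}$ on $\PP^1_K$ is
geometrically trivial, because $(o, y_2, \ldots, y_n)$ specializes to
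$(o, \ldots, o)$. It is trivial at $\infty$, so it is trivial over $K$ by
Theorem \ref{thm-P1}. A global trivialization of $\mc{E}'$ differs from
the given trivialization on the disc at $\theta_1$ by an element
$g' \in G(K[[\pi]])$. Thus our line parametrizes the modifications of the
trivial torsor by the points of $g'g\ell_0$. All but finitely many of
them are trivial. By Lemma \ref{lem-line} the scheme $D$ is supported at
a single $K$-rational point. As $D$ is reduced, $a = 1$.
\end{proof}

\begin{prop}
\label{prop-form}
In Situation \ref{hyp-hecke} there is a form $\tau$ of degree $n$ on the
$k$-vector space $V \otimes_k L$ with the following property. If there is
a nonzero $v \in V \otimes_k L$ with $[v] \in Y(L)$ and $\tau(v) = 0$,
then $H$ is isotropic over $k$.
\end{prop}

\begin{proof}
We have $H^0(Y, \OO(1)) = V^\vee$. By Lemma \ref{lem-theta} the divisor
$\Theta$ is therefore defined by a multilinear form $\tau$ on
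$$
(V \otimes_k k_s)^n = (V \otimes_k L) \otimes_k k_s,
$$
unique up to a scalar. We regard $\tau$ as a form of degree $n$ on this
space. The line it spans is Galois stable, so by Hilbert's Theorem 90 we
may scale $\tau$ to be defined over $k$.

\mni
Let $v$ be as in the statement. Then $y = [v]$ is a $k$-point of $R$
which lies on $\Theta$. The isomorphisms from $E \times \PP^1$ to
$\mc{E}_y$ form an $H$-torsor on $\PP^1_k$. It is trivial away from $z$,
and it is geometrically nontrivial. By Theorem \ref{thm-P1} it is induced
by a cocharacter $\Gm \to H$ over $k$, which cannot be trivial.
\end{proof}

\noindent
So far the field $k$ has been arbitrary. Now we count variables.

\begin{thm}
\label{thm-descent}
Let $k$ be a $C_2$ field of any characteristic and let $H$ be a group of
type $E_8$ over $k$. If $H$ is split by a separable extension $L/k$ of
degree $n \leq 9$, then $H$ is split.
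\end{thm}

\begin{proof}
By Corollary \ref{cor-isoC2} it suffices to show that $H$ is isotropic.
Suppose it is not. Proposition \ref{prop-form} with $Y = \PP^8$ gives an
anisotropic form $\Phi$ of degree $n$ in $9n$ variables over $k$. Since
$k$ is $C_2$ we have $9n \leq n^2$. Thus $n = 9$, and $\Phi$ has exactly
$9^2$ variables.

\mni
Next apply Proposition \ref{prop-form} with $Y$ the quadric. We get a
form $\tau$ of degree $9$ on the space $V \otimes_k L$, which now has
dimension $144$ over $k$. The condition $[v] \in Y(L)$ is one quadratic
equation over $L$, that is, $9$ quadratic equations over $k$. We have
$144 > 4 \cdot 9 + 81$, and the form $\Phi$ allows us to use Lemma
\ref{lem-mixed}. So these $9$ quadrics and $\tau$ have a nontrivial
common zero. Hence $H$ is isotropic after all.
\end{proof}

\section{Inseparable quadratic extensions}
\label{sec-insep}

\noindent
The tower of Theorem \ref{thm-tower} may have inseparable steps. The
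following lemma trades them for separable ones. A reader interested only
in perfect fields can skip it.

\begin{lem}
\label{lem-insep}
Let $k$ be a field of characteristic $2$ and let $L = k(\sqrt{a})$ be an
inseparable quadratic extension. Let $H$ be a group of type $E_8$ over
$k$ which is split over $L$. Then $H$ is isotropic over a separable
extension of $k$ of degree at most $2$.
\end{lem}

\begin{proof}
The orbit of a root vector in $\Lie(G)$ is a smooth subvariety of
dimension $58$. Twisting gives a smooth subvariety $O \subset \hh$
defined over $k$. Choose a Chevalley basis of $\hh_L$ and a root
$\alpha$, and set $h_\alpha = [e_\alpha, e_{-\alpha}]$. The tangent space
to $O$ at $e_\alpha$ contains $[\hh_L, e_\alpha]$. The latter is spanned
by $h_\alpha$, by $e_\alpha$, and by the $56$ vectors $e_\beta$ with
$(\beta, \alpha) = 1$. So the two spaces are equal.

\mni
Let $\partial$ be the $k$-derivation of $L$ with $\partial\sqrt{a} = 1$.
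It induces a map $\partial : \hh_L \to \hh$. The map
$s \mapsto s + \epsilon\,\partial s$ is a homomorphism of $k$-algebras
$L \to L[\epsilon]/(\epsilon^2)$. Hence for every $e \in O(L)$ the vector
$\partial e$ is tangent to $O$ at $e$.

\mni
We claim that $Q(\partial e) \neq 0$ for some $e \in O(L)$. For
$s \in L$ let $e(s) = e_\alpha + sh_\alpha + s^2e_{-\alpha}$ be the
conjugate of $e_\alpha$ by $u_{-\alpha}(s)$. Then
$$
\partial e(s) = \partial e_\alpha + s\,\partial h_\alpha
+ s^2\,\partial e_{-\alpha} + (\partial s)\,h_\alpha .
$$
Since $Q(h_\alpha) = 1$ we have $Q(\partial e(s)) = P(s, \partial s)$ for
a polynomial $P$ over $L$ which is monic of degree $2$ in its second
variable. The pairs $(s, \partial s) = (s_0 + s_1\sqrt{a}, s_1)$ with
$s_0, s_1 \in k$ are Zariski dense in $\AAA^2_L$, as $k$ is infinite.
This proves the claim.

\mni
Fix such an $e$ and set $w = \partial e \in \hh$. After conjugating the
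Chevalley basis we have $e = e_\alpha$. Thus
$$
w = ch_\alpha + \sum\nolimits_{(\beta, \alpha) = 1} c_\beta e_\beta
+ be_\alpha,
$$
and $c^2 = Q(w) \neq 0$ by (\ref{eq-Q}). Conjugation by
$u_\beta(c_\beta/c)$ removes the term $c_\beta e_\beta$ and otherwise
changes only $b$. So $w$ is conjugate over $L$ to an element
$ch_\alpha + b'e_\alpha$. In characteristic $2$ we have
$[h_\alpha, e_\alpha] = 0$, $h_\alpha^{[2]} = h_\alpha$ and
$e_\alpha^{[2]} = 0$. It follows that the element $x = w^{[2]}/Q(w)$ of
$\hh$ is conjugate over $L$ to $h_\alpha$.

\mni
In particular $x$ is semisimple, $x^{[2]} = x$ and $Q(x) = 1$. Choose a
maximal torus $T$ over $k$ with $x \in \Lie(T)$, see Lemma
\ref{lem-torus}. Then $x$ is a Galois invariant element of
$\Lambda/2\Lambda$ with $q(x) = 1$. By Lemma \ref{lem-lattice} the Galois
group preserves a pair of opposite coroots of $T$. These are defined over
a separable extension of degree at most $2$.
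\end{proof}

\section{Main theorem}
\label{sec-main}

\noindent
We can now put the pieces together.

\begin{thm}
\label{thm-main}
Let $k$ be a $C_2$ field of characteristic $2$. For every semisimple,
simply connected group $G'$ over $k$ the set $H^1(k, G')$ is trivial.
\end{thm}

\begin{proof}
First we show that every group $H$ of type $E_8$ over $k$ is split.
Choose a tower $k = k_0 \subset \ldots \subset k_m$ as in Theorem
\ref{thm-tower}. After refining it we may assume that each step is either
separable of degree at most $9$ or inseparable of degree $2$. Every $k_i$
is a $C_2$ field. We prove by descending induction on $i$ that $H$ is
split over $k_i$.

\mni
Suppose $H$ is split over $k_{i+1}$. If $k_{i+1}/k_i$ is separable, apply
Theorem \ref{thm-descent}. If not, then by Lemma \ref{lem-insep} the
group $H$ is isotropic over a separable extension $L/k_i$ of degree at
most $2$. It is split over $L$ by Corollary \ref{cor-isoC2}, and hence
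over $k_i$ by Theorem \ref{thm-descent}. This finishes the induction.

\mni
Thus $G$ is the only group of type $E_8$ over $k$, and $H^1(k, G)$ is
trivial. The same holds over every finite extension of $k$. A general
$G'$ is a product of Weil restrictions of absolutely almost simple,
simply connected groups over finite separable extensions of $k$. By
Shapiro's lemma the factors of type $E_8$ have trivial $H^1$. The other
factors are covered by Theorem \ref{thm-known}.
\end{proof}

\section{Applications}
\label{sec-applications}

\noindent
A field is $C_1$ if every form of degree $d$ in more than $d$ variables
over it has a nontrivial zero.

\begin{cor}
\label{cor-curves}
Let $K$ be the function field of a curve over a $C_1$ field of
characteristic $2$. Every torsor under a semisimple, simply connected
group over $K$ is trivial.
\end{cor}

\begin{proof}
The field $K$ is $C_2$ by \cite{Lang} and \cite{Nagata}. Apply Theorem
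\ref{thm-main}.
\end{proof}

\noindent
The \emph{resolvent degree} $\rd_k(G)$ is the least integer $d$ with the
following property: every $G$-torsor over every extension of $k$ is split
by a tower of finite extensions, each of essential dimension at most $d$
over $k$. Reichstein proves $\rd_k(G) \leq 5$ for every field $k$, see
\cite[Theorem 1.1]{Reichstein}.

\begin{cor}
\label{cor-rd}
Let $k$ be a field of characteristic $2$ and let $G$ be the split group
of type $E_8$ over $k$. Then $\rd_k(G) \leq 4$.
\end{cor}

\begin{proof}
Use the tower of Theorem \ref{thm-tower}, refined as in the proof of
Theorem \ref{thm-main}. An inseparable quadratic step has essential
dimension at most $1$. A separable step is split by a tower as above with
$d = \rd_k(S_9)$, and such towers may be composed, see
\cite[Section 4]{Reichstein}. Finally
$\rd_k(S_9) \leq \rd_{\mathbb{C}}(S_9)$ by
\cite[Theorem 1.3]{Reichstein}, and $\rd_{\mathbb{C}}(S_9) \leq 4$ is
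Hilbert's bound for the equation of degree $9$, see \cite{Hilbert} and
\cite{Dixmier}.
\end{proof}

\begin{rmk}
\label{rmk-other}
Theorem \ref{thm-descent} has no hypothesis on the characteristic. So the
case of $E_8$ over all $C_2$ fields of characteristic $0$ would follow
from the analogue of Theorem \ref{thm-tower}. Our proof of that theorem
does not lift. In characteristic $0$ the Lie algebra has no nonzero
invariants of odd degree, so $\xi_1$, $\xi_2$ and $\xi_3$ have no
counterparts there.
\end{rmk}

\end{document}
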